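\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsfonts,times}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\qed}{~\rule{1.8mm}{1.8mm}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\ri}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\G}{\mathfrak{G}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\Nm}{\mathbf{N}}
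\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ver}{ver}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Bez}{Bez}

\begin{document}

\title{The non-commutative main conjecture for elliptic curves over false Tate curve extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $p=3$ and a large class of semi-stable elliptic curves we deduce the main conjecture of Coates, Fukaya, Kato, Sujatha and Venjakob over a false Tate curve extension from two classical conjectures over abelian fields: the cyclotomic main conjecture and the vanishing of $\mu$-invariants. For curves such as $X_0(11)$ the result is unconditional for infinitely many extensions. The proof establishes the cyclotomic main conjecture for every Artin twist in the tower, together with Kato's congruences between these twists.
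\end{abstract}

\section{Introduction}

Let $E/\Q$ be an elliptic curve of conductor $N$ and $p$ an odd prime of good ordinary reduction. Mazur's cyclotomic main conjecture predicts that the $p$-adic $L$-function of $E$ generates the characteristic ideal of the dual Selmer group over $\Q(\mu_{p^\infty})$. One divisibility is due to Kato \cite{Kato2}, and Skinner and Urban \cite{SU} obtained the other in many cases. In \cite{CFKSV} the conjecture was extended to $p$-adic Lie extensions. The basic non-abelian example is the false Tate curve extension
\[
\Q_{FT}=\bigcup_n\Q(\mu_{p^n},\sqrt[p^n]{m}),\qquad G=\Gal(\Q_{FT}/\Q)=\Z_p(1)\rtimes\Z_p^\times .
\]

We recall the statement. Write $1-a_pX+pX^2=(1-uX)(1-wX)$ with $u\in\Z_p^\times$. For an Artin representation $\rho$ put, as in \cite{Boug},
\[
R(\rho)=e_p(\rho)u^{-v_p(N_\rho)}\frac{P_p(\hat\rho,u^{-1})}{P_p(\rho,w^{-1})}\cdot
\frac{L_{\{p,q|m\}}(E,\rho,1)}{\Omega_+(E)^{\dim\rho^+}\Omega_-(E)^{\dim\rho^-}} .
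\]
Here $\Omega_\pm(E)$ are the N\'eron periods, and in Euler factors $\rho$ is evaluated at arithmetic Frobenius elements. The local constant $e_p(\rho)$ is normalized to be the Gauss sum of $\rho^{-1}$ when $\rho$ is a Dirichlet character of $p$-power conductor. Let $\cX$ be the Pontryagin dual of the $p^\infty$-Selmer group of $E$ over $\Q_{FT}$. Let $S\subset\Lambda(G)=\Z_p[[G]]$ be the Ore set of \cite{CFKSV} and $\partial$ the boundary map of the localization sequence.

\paragraph{Conjecture:} The module $\cX$ is $S$-torsion, and there is $\cL_E\in K_1(\Lambda(G)_S)$ such that $\partial\cL_E=[\cX]$ and $\cL_E(\rho)=R(\rho)$ for every Artin representation $\rho$ of $G$.

\medskip
These are Conjectures 5.7 and 5.8 of \cite{CFKSV}, in the sharper form, without inverting $p$, that is expected when $\mu$-invariants vanish.

Kato \cite{Kato1} reduced the conjecture to commutative statements. Let $U^{(n)}=\ker(\Z_p^\times\to(\Z/p^n)^\times)$ and $\Lambda_n=\Z_p[[U^{(n)}]]$. Let $\chi_n$ be the Kummer character of $\sqrt[p^n]{m}$ over $\Q(\mu_{p^n})$ and $\rho_n$ its induction to $\Q$. Evaluation at the cyclotomic twists of $\rho_n$ defines $\theta_n:K_1(\Lambda(G))\to\Lambda_n^\times$. Kato's theorem says that $(a_n)_{n\ge0}\in\prod\Lambda_n^\times$ is in the image of $(\theta_n)$ if and only if, for all $n\geq1$,
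\begin{equation}\label{kato}
\prod_{0<i\le n}N_{i,n}(c_i)^{p^i}\equiv1 \pmod{p^{2n}},\qquad b_i=\frac{a_i}{N_{0,i}(a_0)},\quad c_i=\frac{b_i}{\phi(b_{i-1})}.
\end{equation}
Here $N_{i,n}$ is the norm and $\phi$ is induced by the $p$-th power map. So two things are needed: the congruences (\ref{kato}) for the $p$-adic $L$-functions of the twists $E\otimes\rho_n$, and the cyclotomic main conjecture for each twist.

Earlier work concerns mostly the first. The values $R(\rho)$ are algebraic by \cite{BougDok} and were tested numerically in \cite{DD}. Bouganis \cite{Boug} proved the congruence for $p=3$ and $n=1$ at the trivial character. Delbourgo and Ward \cite{DW,Ward} obtained versions of (\ref{kato}) modulo $p^{n+1}$ under further hypotheses. For curves with complex multiplication see \cite{BV,Kim}, and for the Tate motive see \cite{Kakde,RW}. For the second, the difficulty is that the cyclotomic twists of $E\otimes\rho_n$ are not self-dual, and that $p$ ramifies both in $\Q(\mu_{p^n})^+$ and in its CM extension.

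We keep the assumptions of \cite{Boug} throughout.
\begin{itemize}
\item[(a)] $E$ is semi-stable, and $p\nmid v_q(\Delta_E)$ for all $q|N$.
\item[(b)] $m>1$ is $p$-th power free and prime to $pN$.
\item[(c)] $E[p]$ is irreducible.
\end{itemize}
We say that \emph{$\mu=0$ for $E$} if the algebraic and analytic $\mu$-invariants of $E$ over $\Q(\mu_{p^\infty})$ vanish, as Greenberg conjectured under (c). For $p=3$, call an odd fundamental discriminant $D>1$ \emph{admissible} if it is prime to $3Nm$, and if $3$ and all primes $q\equiv2\pmod3$ dividing $Nm$ are inert in $\Q(\sqrt D)$. There are infinitely many such $D$. Let $E^D$ be the twist of $E$ by the corresponding character $\epsilon_D$.

\begin{theorem}\label{main}
Let $p=3$ and assume (a), (b), (c). The Conjecture holds in each of the following cases.
\begin{itemize}
\item[(I)] The cyclotomic main conjecture holds for $E$ over $\Q(\mu_{3^\infty})$, and $\mu=0$ for $E$ and for one admissible twist $E^D$.
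\item[(II)] The $3$-adic $L$-function of $E$ is a unit of $\Z_3[[\Z_3^\times]]$, and $3\nmid a_q$ for every prime $q\equiv2\pmod3$ dividing $m$.
\end{itemize}
\end{theorem}

In particular the cyclotomic main conjecture then holds for $E$ over every number field in $\Q_{FT}$, for instance over $\Q(\sqrt[3^n]{m})$. Case (I) has no restriction on ranks, root numbers or $\lambda$-invariants. Case (II) applies to $E=X_0(11)$ (see \cite{DD}). Even there $\cX$ can be large, since primes $q\equiv1\pmod 3$ with $3\,|\,\#E(\mathbb F_q)$, such as $q=67$, may divide $m$. For $p>3$ we obtain only a conditional statement, given in the last section.

The proof has two parts. In the first we project Hida's Rankin--Selberg kernel to $E$ by a Hecke operator built as a determinant from relations in a deformation ring. These operators can be chosen compatibly along the cyclotomic tower, and (\ref{kato}) then follows by counting fixed points. The counting is modelled on Ritter--Weiss and Kakde \cite{RW,Kakde} and is close in spirit to \cite{TV}. The determinant is Tate's generator of the congruence ideal of a complete intersection, and the descent of deformation rings follows Hida \cite{HidaBook}.

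In the second part we prove that the characteristic series of $E\otimes\rho_n$ divides its $p$-adic $L$-function. A character of finite order of a CM field becomes self-dual over a totally real extension. There the method of Bertolini--Darmon \cite{BD} and Nekov\'a\v r \cite{Nek2} applies, but it sees only a product of many $L$-functions. We isolate one factor by adding variables ramified at auxiliary primes whose Euler factors vanish only for that factor and its dual. This gives an identity between leading terms, of the kind conjectured by Mazur and Tate \cite{MT}, at a Zariski dense set of characters, and the identity forces the divisibility. Limits over auxiliary primes go back to Taylor and Wiles. Our use of them is related to \cite{Sw} and \cite{KN}.

\section{Basic Notations}

Unless we say otherwise $p$ is any odd prime. We fix an isomorphism $\mathbb C\cong\overline\Q_p$, write $\cW$ for the Witt vectors of $\overline{\mathbb F}_p$, and write $\doteq$ for equality up to a unit. The Tate module of $E$ is $T$, and $V=T\otimes\Q_p$. At $p$ there is an exact sequence $0\to T^+\to T\to T^-\to0$ with $T^-$ unramified.

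The field $k$ is either $\Q$, or $\Q(\sqrt D)$ with $p=3$ and $D$ admissible. We put $K_j=k(\mu_{p^j})$ and $F_j=K_j^+$. The field $F_j$ has one prime $\p=\p_j$ above $p$, and it ramifies in $K_j$. We let $\alpha=u^{[k:\Q]}$. The letters $t$ and $z$ denote the tautological characters of the cyclotomic $\Z_p$-extension and of the maximal anticyclotomic $\Z_p^d$-extension of $K_j$. They take values in the respective Iwasawa algebras.

\begin{lemma}\label{image}
The images in $\mathrm{Aut}(T)$ of the inertia groups above $N$ generate $SL_2(\Z_p)$.
\end{lemma}

\paragraph{Proof} By (a) such an image is the full unipotent group fixing a line. By (c) some conjugate fixes a line that is different modulo $p$. These two groups generate $SL_2(\Z_p)$. \qed

\paragraph{Selmer complexes:} Let $K=K_j$ and let $Q$ be a finite set of primes of $K$ prime to $pN$. Let $\xi:G_K\to R^\times$ be unramified outside $p$ and $Q$, where $R$ is a complete noetherian local ring with finite residue field. Let $C_Q(\xi)$ be the Selmer complex \cite{Nek1} of $T\otimes\xi^{-1}$, with local condition $T^+$ at $p$, the unramified one at $N$, and zero at $Q$. We use the following standard facts.

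By Lemma \ref{image} and the Euler characteristic formula, $C_Q(\xi)$ is represented by a square matrix over $R$, placed in degrees $1$ and $2$. For a fixed residual character its size is bounded in terms of $\#Q$. Its determinant $g_Q(\xi)$ is defined up to a unit and commutes with change of $R$. For $v\notin Q$ prime to $pN$ there is an exact triangle $C_{Q\cup v}\to C_Q\to R\Gamma_{ur}(K_v,T\otimes\xi^{-1})$, so that
\begin{equation}\label{eulerg}
g_{Q\cup v}(\xi)\doteq P_v(\xi)\,g_Q(\xi),\qquad P_v(\xi)=1-a_v\xi(v)\Nm v^{-1}+\xi(v)^2\Nm v^{-1}.
\end{equation}
Finally, by duality and (a), the Pontryagin dual of $H^2(C_Q(\xi))$ maps onto the group of classes in $H^1(K,T\otimes R^\vee(\xi))$ that are unramified outside $p$ and $Q$ and vanish at $p$ modulo $T^+$. The kernel is a quotient of the local $H^0$ of $T^-\otimes R^\vee(\xi)$.

\section{$p$-adic Rankin--Selberg convolution}

Let $F=F_j$, $K=K_j$, and let $\epsilon$ be the character of $K/F$. Fix a finite set $\Sigma$ of rational primes not dividing $pN$. We use the same letter for the primes above it, and put $\fL=N\prod_{v\in\Sigma}v^2\subset\ri_F$. Let $f$ be the base change to $F$ of the newform of $E$. Let $\tilde f$ be the associated eigenform of level $\fL\p$ with $U_v=0$ for $v\in\Sigma$ and $U_\p=\alpha$.

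Let $\ell$ be a $\Z_p$-valued linear form on the ordinary $p$-integral Hilbert modular forms of parallel weight two, level $\Gamma_0(\fL\p)$ and trivial character. We assume that $\ell$ is a Hecke eigenvector with the eigenvalues of $\tilde f$. Then
\[
\ell(h)=\ell(\tilde f)\,\langle\tilde f^\rho|\tau,h\rangle/\langle\tilde f^\rho|\tau,\tilde f\rangle ,
\]
where $\tau$ is the Atkin--Lehner involution and $\tilde f^\rho$ has the complex conjugate Fourier coefficients.

For a finite set $Q\supset\Sigma$ of primes of $K$ prime to $pN$, let $\G_Q$ be the Galois group of the maximal abelian extension of $K$ that is tame at $Q$ and unramified outside $p$ and $Q$. Let $\G^0=\G^0_j$ be the quotient of $\G_\Sigma$ by the image of $\prod_{v\in\Sigma}\ri_{F,v}^\times$. Ideals of $K$ prime to $p\Sigma$, and ideals of $F$ prime to $p$, have Artin symbols $[\,\cdot\,]$ in $\G^0$. We write $R_Q(\chi)$ for $R(\Ind_K^\Q\chi)$ with the Euler factors removed at $p$ and $Q$ instead of $p$ and $m$.

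\begin{proposition}\label{RS}
There is $\cL_Q\in\cW[[\G_Q]]$ such that, for all $\chi$ of finite order,
\begin{equation}\label{interp}
\cL_Q(\chi)=C_Q\,\chi(t_Q)\,R_Q(\chi).
\end{equation}
Here $t_Q\in\A_F^\times$. The constant $C_Q$ is non-zero if $\ell\neq0$, and up to a unit it is independent of $Q$. A unit multiple of $\cL_Q$ lies in $\Z_p[[\G_Q]]$. One may take the image of $\cL_\Sigma$ on $\G^0$ to be $\ell(eH)$, where $e$ is the ordinary projector and
\begin{equation}\label{kernel}
a(\n,H)=\sum_{(\beta,\fa,\fe,\fd)}\mu(\fe)\,\Nm\fe^{-1}\,\epsilon(\fd)\,[\fd][\fa]^{-1}.
\end{equation}
The sum is over $\beta\in F$ with $\beta$ and $1-\beta$ totally positive and $(1-\beta)\n$ prime to $p$, ideals $\fa\subset\ri_K$ prime to $p\Sigma$ of norm $\beta\n$, and ideals $\fe\,|\,\fL$ and $\fd\,|\,(1-\beta)\n\fe\fL^{-1}$ of $\ri_F$.
\end{proposition}

\paragraph{Proof} This is Hida's construction (\cite{Hida}, and \cite[\S4]{Boug} over $\Q$) with a different section at the tame primes. Let $\pi(\chi)$ be the automorphic induction of $\chi$ and $\nu$ its central character. Take the weight one form $g\in\pi(\chi)$ which away from $\p$ is the theta series summed over ideals prime to $Q$, and whose Kirillov function at $\p$ is $\nu_\p1_{\ri_\p^\times}$.

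Put $\fL_Q=N\prod_{\fl\in Q}N_{K/F}\fl$. Let $\mathcal E$ be the weight one Eisenstein series of character $\nu^{-1}$ attached to the Schwartz function supported on $\fL_Q\ri_v\times\ri_v^\times$ for $v|\fL_Q$, on $\ri_\p^\times\times\ri_\p$ at $\p$, and on $\ri_v^2$ elsewhere. On the unit variables this function is the character that makes $g\mathcal E$ of $\Gamma_0$-type.

Since $g$ is $p$-depleted, we may deplete $\mathcal E$ at $p$ without changing $e(g\mathcal E)$. The Fourier coefficients of the product are then the values at $\chi$ of fixed elements of $\cW[\G_Q]$. Apply $e$, the trace to level $\fL\p$ (which is $p$-integral by the $q$-expansion principle), and $\ell$. This defines $\cL_Q$. Irrationalities enter only through the Gauss sums of $\nu$ at $Q$. These are the values of a unit of $\cW[\G_Q]$, which we can divide out.

If $\nu$ is unramified outside $p$, twist $g$ by $\nu^{-1}$ and $\mathcal E$ by $\nu$. Then $g$ becomes the $p\Sigma$-depleted theta series of $\chi^{-1}$. Up to a value of $\nu$ and a unit, $\mathcal E$ becomes
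\[
\sum_{\fe|\fL}\mu(\fe)\Nm\fe^{-1}\,\mathcal E_0|[\fL\fe^{-1}],\qquad a(\n,\mathcal E_0)=\sum_{\fd|\n}\nu(\fd)\quad(\p\nmid\n).
\]
Multiplying the two expansions gives (\ref{kernel}).

Unfolding writes $\cL_Q(\chi)$ as a constant times a product of local integrals. At $v|\fL_Q$ the section is supported on the identity coset, so the integral is the Dirichlet series $\sum_i a(v^i,\tilde f|\tau)a(v^i,g)\Nm v^{-i}$. If $v\in\Sigma$ only its first term survives, and that term is a $p$-adic unit independent of $\chi$. If $v\notin\Sigma$ the series is, up to sign, the Euler factor of $L(E/K,\chi,1)$ at the primes above $v$ outside $Q$. At $\p$ the local functional equation of $\pi(\chi)$ gives the $\gamma$-factor of $\chi$ twisted by the unit root, as in \cite{Hida} and \cite[\S5]{Boug}. Local constants are inductive in degree zero, so this is a constant multiple of the factor at $p$ in $R_Q(\chi)$. All remaining factors depend on $\chi$ only through a value of $\nu$. \qed

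\medskip
When working up to units we take $\cL_Q$ with coefficients in $\Z_p$. From (\ref{interp}), for $\xi$ unramified at $v$,
\begin{equation}\label{eulerL}
\cL_{Q\cup v}(\xi)\doteq P_v(\xi)\,\cL_Q(\xi).
\end{equation}

\section{Congruences between the layers}

Fix $n$. Put $\Gamma=\Gal(K_n/K_1)$ and $\Gamma_j=\Gal(K_n/K_j)$ for $1\le j\le n$.

\subsection{Coherent families}

\begin{definition}
Let $\Omega$ be a $\Gamma$-set and $\Omega_j=\Omega^{\Gamma_j}$. A family of $\Gamma$-invariant functions $c_j:\Omega_j\to\Z_p$ is \emph{coherent} if $c_{j+1}(\omega)\equiv c_j(\omega)\pmod{p^{j+1-i}}$ whenever $i\le j<n$ and $\omega\in\Omega_i$.
\end{definition}

If $c_j$ is extended by zero, the condition says that $c_{j+1}-c_j$ is a trace from $\Gamma/\Gamma_{j+1}$. Coherence is preserved by products, by pull-back along equivariant maps, and by push-forward of finitely supported families. By Euler's theorem it holds if $c_{j+1}=c_j^p$ on $\Omega_j$. We call such a family \emph{multiplicative}.

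Let $Z$ be a finite free $\Gamma$-set of variables and $S_j=\Z_p[Z/\Gamma_j]$. We identify the monomials of $S_j$ with the $\Gamma_j$-fixed monomials of $S_n$, by sending a variable to the product over its orbit. So we can speak of coherent families of polynomials $h_j\in S_j$, and they form a ring.

For $y\in S_n$ let $t_i(y)$ be the family that is $0$ for $j<i$ and is the image of $\tr_{\Gamma/\Gamma_i}N_{\Gamma_i/\Gamma_j}(y)$ in $S_j$ for $j\geq i$. On expanding the product it is the push-forward of a multiplicative family, so it is coherent. If a coherent family vanishes for $j<i$, its $i$-th member is a trace, and so agrees with that of some $t_i(y)$. Hence the $t_i(y)$ span the coherent families. It follows that equivariant substitutions of polynomials for the variables preserve coherence.

Let $I=\{1,\dots,r\}\times\Gamma$. Take variables $x_i,A_{i0},A_{il}$ for $i,l\in I$, and $s_g$ for $g\in\Gamma$. Let $h$ be a coherent family in the $x_i$ and $s_g$ without constant term. Put all $s_g$ equal to one variable $s$, and set
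\[
f_i=\sum_lA_{il}x_l+A_{i0}s .
\]
Write $h_j$ as a combination of the $x_l$ and $s$ by successive divided differences. Let $\Bez_j$ be the determinant of the resulting square matrix, which expresses $((f_i)_{i\in I/\Gamma_j},h_j)$ in terms of $((x_l)_{l\in I/\Gamma_j},s)$. The family $\Bez$ need not be coherent, because $\Gamma$ fixes $s$. The next lemma is a substitute.

\begin{lemma}\label{bez}
There is a coherent family $D$ such that, after putting $s_g=s$, one has $D_j=sB_j$ with $B_j\equiv\Bez_j$ modulo the $f_i$.
\end{lemma}

\paragraph{Proof} Let $y_i=\sum_lA_{il}x_l$. Let $\Delta_j$ be the determinant of the $y_i$, $i\in I/\Gamma_j$, as linear forms in the $x_l$, $l\in I/\Gamma_j$. Its terms are indexed by the $\Gamma_j$-equivariant permutations of $I$. As $p$ is odd, such a permutation has the same sign on $I/\Gamma_j$ and on $I/\Gamma_{j+1}$. So $\Delta$ is coherent.

Choose a monomial order in which $A_{ii}x_i$ is the leading term of $y_i$ and of $f_i$. These terms are pairwise coprime. Hence $S_j$ is the direct sum of the ideal $(y_i)$ and the span of the monomials divisible by no $A_{ii}x_i$, and both summands are $\Gamma$-stable. So a trace that lies in $(y_i)$ is the trace of an element of $(y_i)$. The same monomials form a basis modulo the $f_i$, so $s$ is not a zero divisor modulo the $f_i$.

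By Cramer's rule $\Delta_jh_j(x,0)\in(y_i)$. We claim that there is a coherent family $\Psi$, lying in the ideal generated by further variables $Y_i$, with $\Psi|_{Y=y}=\Delta\,h(x,0)$. Suppose that equality holds below the index $j$. The difference at $j$ is a trace and lies in $(y_i)$, so it equals $\tr(\sum q_iy_i)$. Adding $t_j(\sum q_iY_i)$ to $\Psi$ gives equality at $j$, and the claim follows by induction.

Let $D$ be the sum of $\Delta\cdot(h-h(x,0))$ and of $\Psi$ with $Y_i=-A_{i0}s_g$ for $i=(a,g)$. It is coherent. After putting $s_g=s$ it is divisible by $s$, and $D_j\equiv\Delta_jh_j$ modulo the $f_i$. A column operation gives $s\Bez_j\equiv\Delta_jh_j$ as well. Now cancel $s$. \qed

\subsection{The choice of the linear forms}

Let $R_j$ be the universal ring for the deformations of $E[p]|_{G_{F_j}}$ that have cyclotomic determinant, are unramified outside $pN\Sigma$, have unipotent inertia at $N$, and have at $\p_j$ an unramified quotient of rank one. Let $U\in R_j$ be the eigenvalue of Frobenius on this quotient. Let $\Phi_\Sigma=\wp/\wp^2$, where $\wp$ is the kernel of the map $R_1\to\Z_p$ given by $T$.

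\begin{theorem}\label{cong}
There are linear forms $\ell_j$ over $F_j$, $1\le j\le n$, as in Section 3, whose measures $\cL_j=\ell_j(eH)\in\Z_p[[\G^0_j]]$ are $\Gamma$-invariant and satisfy
\begin{equation}\label{trace}
\cL_{j+1}-\ver(\cL_j)\in\tr_{\Gamma/\Gamma_{j+1}}\Z_p[[\G^0_{j+1}]].
\end{equation}
If $\Phi_\Sigma$ is finite, then $\ell_1(\tilde f)\doteq\#\Phi_\Sigma$.
\end{theorem}

\paragraph{Proof} \emph{Descent.} Let $\varrho$ be the universal deformation over $R_n$, in a basis adapted to its filtration at $\p_n$. Let $\sigma$ be an element of the inertia group at $\p_1$ that generates $\Gamma$. It acts on $R_n$ by universality. By Schur's lemma there is a unique matrix $C$, lifting the action of $\sigma$ on $E[p]$ and with cyclotomic determinant, such that
\[
\varrho(\sigma g\sigma^{-1})=C\,\sigma(\varrho(g))\,C^{-1}.
\]
The two residual characters at $\p_n$ differ on inertia, so $C$ is upper triangular and $\sigma$ fixes $U$. Let $\gamma$ be the lower right entry of $C$. For $d=p^{j-1}$, uniqueness shows that in $R_j$ the product $C\sigma(C)\cdots\sigma^{d-1}(C)$ is the image of $\sigma^d$ under the universal deformation. Hence
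\begin{equation}\label{norm}
h_j:=\prod_{g\in\Gamma/\Gamma_j}g\gamma-1\quad\text{vanishes in }R_j .
\end{equation}
Conversely, over the ring of $\Gamma$-coinvariants of $R_n$ modulo $\gamma-1$, the rule $\sigma\mapsto C$ extends $\varrho$ to a deformation over $F_1$ of the required type. So this ring is $R_1$.

\emph{Relations.} Choose pairwise non-conjugate primes $v_1,\dots,v_r\nmid p\fL$ of $F_n$, split completely over $F_1$, and identify the set of their conjugates with $I$. Map $P=\Z_p[[(x_v)_{v\in I},s]]$ to $R_n$ by
\[
x_v\mapsto\tr\varrho(\Frob_v)-a_v,\qquad s\mapsto1-U/\alpha .
\]
With enough primes this is onto. Lift $\gamma$ to $P$. By the first step $R_1$ is the quotient of $\Z_p[[x_1,\dots,x_r,s]]$ by $\gamma-1$ and the image of $J=\ker(P\to R_n)$. The differentials of these elements at the origin span a submodule of $\Z_p^{r+1}$ with quotient $\Phi_\Sigma$. After changing $\gamma$ by an element of $J$, we may assume that it is spanned by the differentials of $\gamma$ and of $r$ elements $f_1,\dots,f_r\in J$. Their conjugates form a family $(f_i)_{i\in I}$ in $J$, which we write equivariantly as $\sum A_{il}x_l+A_{i0}s$. Together with (\ref{norm}) this defines $\Bez_j\in R_j$. By Cramer's rule it is killed by $s$ and all $x_v$, and $\Bez_1(0)\doteq\#\Phi_\Sigma$ if $\Phi_\Sigma$ is finite.

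\emph{Hecke operators.} Let $\m$ be the maximal ideal of $\tilde f$ in the ordinary Hecke algebra over $F_j$, and $e_\m$ its idempotent. As in \cite[\S4.2]{DDT}, the localization at $\m$ is reduced and $U_v=0$ in it for $v\in\Sigma$. It receives a map from $R_j$ with $U\mapsto U_\p$. The only eigenform at $\m$ killed by $s$ and all $x_v$ is $\tilde f$, since the representation of such a form is $V$ twisted by a character of $\Gamma_j$ with trivial square. Therefore
\[
\ell_j(h)=a(1,\Bez_j\,e_\m h)
\]
is a linear form as in Section 3, and $\ell_j(\tilde f)=\Bez_j(0)$. If the $v_a$ were chosen numerous enough to separate maximal ideals for every $j$, then
\begin{equation}\label{idem}
e_\m=\lim_M\ \prod_{v\in I/\Gamma_j}(1-x_v^{M!})\prod_{g\in\Gamma/\Gamma_j}(1-s_g^{M!})\ \sum_{\ff}\mu(\ff)U_\ff^{M!},
\end{equation}
where $s_g=s$ and $\ff$ runs over the square-free products of primes in $\Sigma$.

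\emph{Counting.} The trace ideal is closed. So we may fix $M$ in (\ref{idem}) and replace $A_{il},A_{i0},\gamma$ by polynomial approximations, keeping equivariance and $\gamma(0)=1$. In the $g$-th conjugates we write $s_g$ for $s$. The approximate $f_i$ tend to zero on the $\m$-part, so we may also replace $\Bez_j$ by the $B_j$ of Lemma \ref{bez}.

Multiply $D$ by the two products in (\ref{idem}), and substitute $x_v=T_v-a_v$ and $s_g=1-U'_g$. We get a coherent family $\sum d_j(\mathbf t,\mathbf u)\,\mathbf t\mathbf u$, where $\mathbf t$ runs over monomials in the $T_v$ and $\mathbf u$ over monomials in the $U'_g$. Choose $M'$ such that all $\mathbf u$ occurring for the index $j$ have degree at most $M'p^j$. Dividing by $s=1-U_\p/\alpha$, our operator is
\[
\sum_{\mathbf t,\mathbf u,\ff}\ \sum_{\deg\mathbf u\le a\le M'p^j}d_j(\mathbf t,\mathbf u)\,\alpha^{-a}\mu(\ff)\ \mathbf t\,U_\p^a\,U_\ff^{M!}.
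\]
Write $a(1,\mathbf t\,h)=\sum_{\n'}c(\mathbf t,\n')\,a(\n',h)$. The integer $c(\mathbf t,\n')$ is a product of local factors over $I/\Gamma_j$.

Let $\Omega$ be the set of tuples $(\mathbf t,\mathbf u,\ff,a,\n',\beta,\fa,\fe,\fd)$ over $F_n$, with $\deg\mathbf u\le a\le M'p^n$ and with $(\beta,\fa,\fe,\fd)$ as in (\ref{kernel}) for $\n=\p_n^a\ff^{M!}\n'$. Then $\Omega_j$ is the analogous set over $F_j$. Indeed, invariant ideals prime to $p$ descend, and as $\beta\in F_j$ and $\beta\n$ is prime to $p$, so does $\p_n^a$. The weight of a tuple is
\[
d_j(\mathbf t,\mathbf u)\cdot\alpha^{-a}\mu(\ff)\,c(\mathbf t,\n')\,\mu(\fe)\Nm\fe^{-1}\epsilon(\fd).
\]
The first factor is coherent and the rest is multiplicative on $\Omega$. So the weights are coherent. Finally, the symbol $[\fd][\fa]^{-1}$ of a tuple of $\Omega_j$, computed over $F_{j+1}$, is the transfer of its symbol over $F_j$. Summing over $\Omega_{j+1}$ gives (\ref{trace}). \qed

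\medskip
A character that comes from $K_1$ is $\Gamma$-invariant, so it kills traces modulo $p$. Hence, for a character $\xi$ of $\G^0_1$ with values in any Iwasawa algebra,
\begin{equation}\label{modp}
\cL_n(\xi|_{K_n})\equiv\cL_1(\xi^{p^{n-1}})\pmod p .
\end{equation}

\subsection{Kato's congruences}

Now let $k=\Q$ and $G_j=\Gal(\Q_{FT}/K_j)$. Then $G_j^{ab}=\Z/p^j\times U^{(j)}$, and the transfer is $(a,\gamma)\mapsto(pa,\gamma^p)$. A character $\chi$ of $\Z/p^j$ maps $\Z_p[[G_j^{ab}]]$ to $\Lambda_j[\chi]$. We write $\mathbf 1$ for the trivial character.

\begin{lemma}\label{log}
Let $\lambda_j\in\Z_p[[G_j^{ab}]]$, $j\le n$, be $\Gamma$-invariant elements satisfying (\ref{trace}), with $\mathbf 1(\lambda_1)\not\equiv0\pmod p$. Suppose that there are $b_i$ in the localization $(\Lambda_i)_{(p)}$ such that $\chi(\lambda_j)/\mathbf 1(\lambda_j)=N_{i,j}(b_i)$ for all $\chi$ of order $p^i$. Then the $b_i$ satisfy (\ref{kato}).
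\end{lemma}

\paragraph{Proof} We localize at $p$ and complete. By (\ref{trace}) all $\lambda_j$ become units. For $n=1$ the claim follows from $b_1\equiv1\pmod p$. For $n\geq2$ write $\lambda_n/\ver(\lambda_{n-1})=1+x$, where $x$ is a trace.

The trace of $a\in\Z/p^n$ is $p^{n-1}[a]e_{\langle pa\rangle}$, where $e_C$ is the idempotent of a subgroup $C$. So the coefficient of $[0]$ in $x$ is divisible by $p^{n-1}$. A product of such idempotents has denominator at most $p^{n-1}$. So for $l\ge2$ the coefficient of $[0]$ in $x^l/l$ has valuation at least $(l-1)(n-1)-v_p(l)\ge n-1$. By Fourier inversion,
\[
\sum_\chi\log\chi(1+x)\equiv0\pmod{p^{2n-1}}.
\]
We also have $p^n\log\mathbf 1(1+x)\equiv0\pmod{p^{2n-1}}$. For $\chi$ of order $p^i>1$,
\[
\frac{\chi(1+x)}{\mathbf 1(1+x)}=\frac{N_{i,n}(b_i)}{\phi(N_{i-1,n-1}(b_{i-1}))}=N_{i,n}(c_i),
\]
because $b_0=1$ and $\phi:\Lambda_{i-1}\to\Lambda_i$ is an isomorphism for $i\ge2$. Thus
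\[
\sum_{i=1}^n(p-1)p^{i-1}\log N_{i,n}(c_i)\equiv0\pmod{p^{2n-1}}.
\]
Multiply by $p/(p-1)$ and exponentiate. \qed

\begin{lemma}\label{wall}
Let $M$ be a square matrix over $\Z_p[[G_1]]$, and let $\lambda_j\in\Z_p[[G_j^{ab}]]$ be the determinant of its restriction of scalars to $\Z_p[[G_j]]$. Then the $\lambda_j$ satisfy (\ref{trace}).
\end{lemma}

\paragraph{Proof} This is Wall's congruence, see \cite{RW}. We may assume that $M_{ab}=\sum_gm_{abg}\,g$ are finite sums. The terms of $\lambda_j$ are indexed by the functions $(\tau,a)\mapsto(g,b)$, for $\tau\in\Gamma/\Gamma_j$, such that $(\tau,a)\mapsto(\tau g,b)$ is a permutation. These are the $\Gamma_j$-fixed terms of $\lambda_n$. Their weights $\pm\prod m_{abg}$ are multiplicative, and their group elements correspond under transfer. \qed

\section{The first layer for $p=3$}

In this section $p=3$, so that $F_1=k$ is unramified at $p$. Put $d=[k:\Q]$. We take Petersson products modulo the centre and do not divide by the volume. The constant in (\ref{interp}) is computed as in \cite[\S\S4--5]{Boug}, since the integrals at the tame primes and the discriminant of $k$ contribute only units. It is
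\begin{equation}\label{const}
C_\Sigma\doteq\frac{\ell_1(\tilde f)\,(\Omega_+(E)\Omega_-(E))^{d}}{\pi^{2d}\langle\tilde f^\rho|\tau,\tilde f\rangle}.
\end{equation}

\begin{proposition}\label{first}
(i) If $k=\Q$, then $C_\Sigma$ is a unit for every $\Sigma$.

(ii) Let $\Sigma$ be the set of primes dividing $m$. Take $k=\Q(\sqrt D)$ in case (I) of Theorem \ref{main} and $k=\Q$ in case (II). Then $\cL_1(z)\not\equiv0\pmod p$.
\end{proposition}

\paragraph{Proof} (i) By Wiles' theorem \cite{Wiles,DDT}, $\#\Phi_\Sigma$ is the congruence number of $\tilde f$. The claim is then the period relation of \cite[\S6]{Boug}, see also \cite[\S4.4]{DDT}.

(ii) In case (II), part (i) shows that the measure for the empty set is a unit, and that $\cL_1(z)\doteq\prod_{v|m}P_v(z)$. If $v$ is split over $F_1$, its Frobenius has infinite order in the anticyclotomic tower, so $P_v(z)\not\equiv0$. If $v=q$ is inert, then $P_v(z)\equiv-a_q^2\not\equiv0$.

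In case (I) all primes of $k$ above $Nm$ split in $K_1$. Let $B/k$ be the quaternion algebra ramified exactly at the real places. Let $\varphi$ be a primitive $\Z_p$-valued eigenfunction of level $N$ on $B$ corresponding to $f$, and $\langle\varphi,\varphi\rangle$ its norm for the usual pairing, weighted by the orders of the stabilizers.

We use Fujiwara's theorem \cite{Fu}. As $p$ is unramified in $k$ and $E[p]$ is absolutely irreducible over $k(\mu_p)$, the ring of minimally ramified flat deformations is a complete intersection, it equals the localized Hecke algebra, and the localized module of forms on $B$ is free over it. The pairing on this module is perfect. To see this, add level $\Gamma_0(v)$ at a prime with $\Nm v\equiv-1$ and $a_v\not\equiv0\pmod3$. This removes the $3$-torsion of the stabilizers and replaces the module by two copies of itself, with an invertible matrix of degeneracy maps. It follows that the cotangent space of the minimal ring has order $\doteq\langle\varphi,\varphi\rangle$. Put
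\[
c=(\alpha^2-1)\prod_{v\in\Sigma}(\Nm v-1)\big(a_v^2-(\Nm v+1)^2\big).
\]
The local computations of \cite[\S3.5, \S4.4]{DDT} show that $\#\Phi_\Sigma$ divides $c\langle\varphi,\varphi\rangle$ and that $\langle\tilde f^\rho|\tau,\tilde f\rangle\doteq c\langle f,f\rangle$.

Let $\Theta$ be the anticyclotomic theta element formed from the values at CM points of the ordinary stabilization $\varphi_\alpha$. For an anticyclotomic character $\kappa$ of conductor $\p^s$, $s\ge1$, the Waldspurger formula of \cite{CST} reads
\[
\Theta(\kappa)\Theta(\kappa^{-1})\doteq|D_{K_1}|^{1/2}\Nm\p^s\,\frac{\langle\varphi,\varphi\rangle\,L(E/K_1,\kappa,1)}{\pi^4\langle f,f\rangle}.
\]
Since $|D_{K_1}|^{1/2}\Nm\p^s\doteq e_p(\Ind\kappa)$, we see from (\ref{const}) that $\cL_1(\kappa)$ divides $\Theta(\kappa)\Theta(\kappa^{-1})\prod_{v|m}P_v(\kappa)$. A power series that is non-zero modulo $p$ takes values of arbitrarily small valuation at such $\kappa$. The $P_v(z)$ are non-zero modulo $p$, so it remains to see that $\Theta\not\equiv0$.

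We follow Vatsal \cite{V}. Let $\Delta$ be the torsion subgroup of $\hat K_1^\times/K_1^\times\hat k^\times\prod_{v\nmid p}\ri_{K_1,v}^\times$. The coefficients of $\Theta$ are unit multiples of the sums $\sum_{\delta\in\Delta}\varphi_\alpha(\delta x)$, where $x$ runs over a Galois orbit of CM points of conductor $\p^s$. As $K_1/k$ is unramified outside $\p$, no $\delta\ne1$ is represented by an idele that is trivial at $\p$. So \cite[Corollary 2.10]{CV} applies: for large $s$ the tuples $(\delta x)_\delta$ reduce onto all tuples of ideal classes of $B$ allowed by their reduced norms. Every norm class occurs for $x$, as $K_1/k$ is ramified. If $\Theta\equiv0$, then varying one coordinate shows that $\varphi_\alpha$ modulo $p$ factors through the reduced norm. By strong approximation so does $\varphi$ modulo $p$. This contradicts Lemma \ref{image}. \qed

\section{Towards the main conjecture}

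In this section $\Sigma$ is the set of primes dividing $m$. We put $K^0=\Q(\mu_{p^n})$, $K=K_n=kK^0$ and $F=F_n$. Over $K^0$ we have the elements $g_\Sigma(\chi_nt)$ and $\cL_\Sigma(\chi_nt)$, the latter formed with the linear form $\ell_n$ of Theorem \ref{cong}. If $k\neq\Q$ we also have their analogues for $\chi_n\epsilon_Dt$, formed with the primes of $D$ added to $\Sigma$.

\begin{theorem}\label{div}
Assume that $\cL_1(z)\not\equiv0\pmod p$ for the field $k$, and that $g_\Sigma(\chi_nt)\neq0$. If $k\ne\Q$, assume also that both elements attached to $\chi_n\epsilon_Dt$ are non-zero. Then, over $K^0$, $g_\Sigma(\chi_nt)$ divides $\cL_\Sigma(\chi_nt)$ up to a power of $p$.
\end{theorem}

\subsection{Self-dual twists}

Let $F'/F$ be a cyclic $p$-extension unramified at $N$, and $K'=KF'$. Suppose that there is a totally definite quaternion algebra $B/F'$ whose finite ramified primes are the divisors of $N$ inert in $K'$. Fix an integral eigenfunction $\varphi$ of level $N$ on $B$ corresponding to $E$. For a ring class character $\xi$ of conductor $\fc$ prime to $N$, let $\Theta(\xi)=\sum\xi(a)\varphi(x_a)$, summed over the orbit of a CM point of conductor $\fc$. By \cite{CST}, for complex $\xi$,
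\begin{equation}\label{wald}
\Theta(\xi)\Theta(\xi^{-1})=C\,u_\fc^2\,\Nm\fc\cdot L(E/K',\xi,1),
\end{equation}
where $C\ne0$ is independent of $\xi$ and $u_\fc$ divides a fixed integer.

Fix a ring class character $\chi$ of $K'$ unramified at $N$, with values in the integers $\ri$ of a $p$-adic field. Fix also a finite set $S_0$ of primes, containing those above $pN$ and those where $\chi$ ramifies. For each $i$ let $Q_i$ be a non-empty set of primes of $F'$ outside $S_0$ that split in $K'$. Let $x_i$ be a ring class character of $p$-power order and conductor $\prod_{v\in Q_i}v$, with values in $\ri/p^i$. Put $\xi_i=\chi x_i$. ``Bounded'' means independently of $i$. We assume that
\begin{itemize}
\item[(1)] at each prime of $Q_i$ there is an inertia element $\iota$ such that $x_i(\iota)-1$ has bounded valuation;
\item[(2)] for $v\in S_0$ the values $x_i(v)$ lie in a sufficiently small fixed neighbourhood of $1$.
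\end{itemize}

\begin{proposition}\label{BDprop}
Suppose that there are classes $s_i\in H^1(K',T\otimes\xi_i)$ of order tending to infinity, which are unramified outside $S_0\cup Q_i$ and vanish above $p$ modulo $T^+$. Then the valuation of $\Theta(\xi_i)\Theta(\xi_i^{-1})$ tends to infinity.
\end{proposition}

\paragraph{Proof} We follow \cite{BD,Nek2} and drop the index $i$. By Lemma \ref{image} we can fix $g\in G_{F'}\setminus G_{K'}$ acting on $T$ as $\mathrm{diag}(1,\lambda)$ with $\lambda^2\ne1$. Let $e_1^*,e_2^*$ be the coordinates on $T$.

\emph{Choice of a prime.} Let $L/K'$ be the field cut out by $T/p^i$, $\chi$ and $x$. Its Galois group has a central element acting as $-1$ on $T\otimes\xi$, so restriction to $G_L$ preserves the order of $s$. The span of $s(G_L)$ is stable under $SL_2(\Z_p)$. So the homomorphism $a(h)=e_1^*s(h)$ on $G_L$ has the same order as $s$. Put $b(h)=a(ghg^{-1})$. Conjugation by an element $\iota$ as in (1) multiplies $a$ by $x(\iota)$ and $b$ by $x(\iota)^{-1}$. Hence the order of $a+b$ tends to infinity. Now
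\[
e_1^*s((hg)^2)=a(h)+b(h)+e_1^*s(g^2).
\]
By Chebotarev's theorem there is therefore a prime $\q\notin S_0\cup Q$ of $F'$, inert in $K'$, with the following properties. Its Frobenius acts on $T/p^i$ as $g$, and if $\Frob$ denotes its Frobenius over $K'$, then the order of $e_1^*s(\Frob)$ tends to infinity. In particular $a_\q\equiv\Nm\q+1$ and $\Nm\q\equiv\lambda$ modulo $p^i$.

\emph{A ramified class.} Shrink the level at a prime dividing $N$ so that it is neat. This multiplies $\Theta$ by a divisor of a fixed integer. Let $J$ be the Jacobian of the Shimura curve whose algebra differs from $B$ at $\q$ and at one real place. We localize at the maximal ideal of $E[p]$ in the algebra of the $T_v$, $v\nmid N\q$, so that CM points give points of $J$.

We use the following consequences of the \v Cerednik--Drinfeld uniformization \cite{BD,Nek2}. Over $K'_\q$ the variety $J$ has split toric reduction. The vertices of the dual graph are two copies of the set on which $\varphi$ is defined, adjacency is given by $T_\q$, and the CM points of conductor $\fc$ reduce to the vertices $x_a$. The $p$-part $\Phi$ of the component group is the cokernel of the Laplacian in degree zero. Moreover $\Phi$ embeds in $H^1(I_\q,T_pJ)=(T_pJ)_{I_\q}(-1)$, compatibly with the Kummer map, and $\Frob$ acts trivially on $\Phi$ and by $\Nm\q^{-2}$ on the quotient.

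As $a_\q\equiv\Nm\q+1$, the function $\varphi$ defines a map $\Phi\to\Z/p^i$. Composing it with $\Frob-\Nm\q^{-2}$ gives a $\Frob$-invariant linear form on $(T_pJ/\mathcal I)(-1)$, where $\mathcal I=(p^i,T_v-a_v)$. By the Eichler--Shimura relation and Lemma \ref{image}, $T_pJ/\mathcal I\cong T\otimes M$ with trivial action on $M$ (see \cite{BLR} and \cite[Theorem 2.22]{Ch}). Write the linear form as $e_1^*\otimes\nu_1+e_2^*\otimes\nu_2$. Invariance gives $(\lambda^2-1)\nu_1=0$.

Push the Kummer classes of the CM points forward by $1\otimes\nu_2$, and take the corestriction twisted by $\xi^{-1}$. We obtain $\kappa\in H^1(K',T\otimes\xi^{-1})$. The first coordinate of its residue at $\q$ is killed by $\lambda^2-1$. The second is $(1-\lambda^{-2})\Theta(\xi^{\pm1})$ plus an element killed by $\lambda^2-1$.

\emph{Reciprocity.} We claim that at every $v\neq\q$ the local pairing of $\kappa$ and $s$ has bounded order. Outside $S_0\cup Q$ both classes are unramified. At $Q$, and at the primes of $S_0$ not above $p$, the whole local $H^1$ has bounded exponent. This follows from (1) and (2), because $V\otimes\chi^{\pm1}$ has no local invariants.

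At $v|p$ the localized $p$-divisible group of $J$ is ordinary, so Kummer classes are unramified in its \'etale quotient. Thus $\kappa$ modulo $T^+$ is trivial on a fixed open subgroup of inertia. It has bounded order by (2), as $u$ is not a root of unity. So $s$ and a bounded multiple of $\kappa$ both come from $T^+$, and they pair to zero. This proves the claim.

By global reciprocity the pairing at $\q$ has bounded order. Hence so has $\Theta(\xi^{\pm1})\,e_1^*s(\Frob)$, and the proposition follows. \qed

\subsection{Auxiliary primes}

Let $\tau$ be a $p$-adic character of $U^{(n)}$ at which $g_\Sigma(\chi_nt)$ vanishes, and put $\xi_0=\chi_n\tau$, with values in $\ri$. We work over $K^0$. After inverting $p$, the space $H^1(C_\Sigma(\xi_0))$ and the linear dual of $H^2(C_\Sigma(\xi_0))$ have the same dimension $r\geq1$. They embed in $H^1(K^0,V\otimes\xi_0^{\mp1})$. Indeed $\xi_0$ is ramified at every prime of $\Sigma$ by (b). Also $V^-\otimes\xi_0^{\pm1}$ has no invariants at $p$, since $\xi_0$ has finite order if it is unramified there.

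Let $M$ be the maximal extension of $K$ unramified outside $pm$. Let $\iota_N$ be an inertia element above $N$ acting non-trivially on $T$. If $k\neq\Q$, let $\iota_D\in G_{K^0}$ be an inertia element above $D$ that is non-trivial on $K$. Its square fixes $M$. If $k=\Q$, put $\iota_D=1$.

By Lemma \ref{image}, a non-zero class in either space restricts to a homomorphism on $G_{M(T)}$ whose values span $V\otimes\ri$. So we can choose successively $h_1,\dots,h_r\in G_{M(T)}$ such that, with $\sigma_j=\iota_D\iota_Nh_j$,
\begin{equation}\label{eval}
\text{evaluation maps each of the two spaces isomorphically onto }\bigoplus_j(V\otimes\ri)/(\sigma_j-1).
\end{equation}

Suppose that a prime $\fl$ of $K^0$ splits completely in the field generated by $\mu_{p^i}$ and the $p^i$-th roots of all elements whose divisor is divisible by $p^i$. Then class field theory gives $x_\fl:G_{K^0}\to\Z/p^i$, totally ramified at $\fl$ and unramified elsewhere. This field is unramified outside $p$, so it lies in $M$ and is fixed by the $\sigma_j$. Let $c$ be complex conjugation. For integers $i\geq b$ we choose such primes, of degree one and with distinct residue characteristics, as follows.
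\begin{itemize}
\item The prime $\fw$ depends only on $b$ and has a character modulo $p^b$. The prime $\fr$ has a character modulo $p^i$. Both split in $K$ and have Frobenius $-1$ on $E[p]$.
\item The primes $\fl_1,\dots,\fl_r$ have characters modulo $p^i$. As $i\to\infty$, $\Frob_{\fl_j}$ tends to $\sigma_j$ on the maximal extension unramified outside $pNmD$. Moreover
\[
x_\fw(\fl_j)=0,\qquad x_\fw(\fl_j^c)=1,\qquad(x_\fr-x_\fr^c)(\fl_j)=1 .
\]
\end{itemize}
The last three conditions concern fields totally ramified at $\fw$, $\fw^c$ and $\fr$, so they are independent of the others. Let $Q$ consist of $\Sigma$, these primes and their complex conjugates. Over $K$ consider the character
\[
\xi=\chi_n\,t\,z\cdot W^{x_\fw}X^{x_\fr-x_\fr^c}\prod_j(1+y_j)^{x_{\fl_j}}(1+y'_j)^{x_{\fl_j}^c},
\]
where $W,X,1+y_j,1+y_j'$ are generators of the corresponding cyclic groups.

We let $i\to\infty$ and then $b\to\infty$ along non-principal ultrafilters. By compactness $\cL_Q(\xi)$ has a limit $\cL$, a power series in $W-1,X-1,y,y'$ over the Iwasawa algebra of $t$ and $z$. The Selmer complexes are given by matrices of bounded size. So they also have limits, along with their triangles and pairings, and $g_Q(\xi)$ has a limit $g$. We keep the same letters after the first limit only, when $W^{p^b}=1$.

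The Euler factors at $\fw,\fr$ and their conjugates are units. Those at $\fl_j$ and $\fl_j^c$ tend to $(1-\xi(\fl_j))^2$ and $(1-\xi(\fl^c_j))^2$. Modulo $(y,y')$ these are unit multiples of $(X-1)^2$ and $(W-X)^2$. Let $\Psi$ be $\cL$ or $g$. By (\ref{eulerg}) and (\ref{eulerL}) we may define $[\Psi]_0$ and $[\Psi]_1$ by
\begin{align*}
\Psi|_{y=y'=0}&\equiv[\Psi]_0\,(X-1)^{2r}&&\bmod (X-1)^{2r+1},\\
\Psi|_{X=1}&\equiv[\Psi]_1\,y_1\cdots y_r&&\bmod (y,y')^{r+1}.
\end{align*}
The second formula follows by induction on the number of primes $\fl_j$ in $Q$. Indeed at $X=1$, $y_j=0$ the series is an Euler factor of order at least $2$ times a series of order at least $r-1$.

The same constructions can be made over $K^0$, without $z$, and we mark them by a superscript $0$. Removing the primes $\fl_j^c$ gives
\begin{equation}\label{shape}
[\Psi^0]_0\doteq(W-1)^{2r}\,\Psi^0_{\Sigma\cup\fw}(\chi_nt\,W^{x_\fw}),\qquad
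[\Psi^0]_1=(W-1)^{2r}\,\delta(\Psi),
\end{equation}
for a power series $\delta(\Psi)$ in $W-1$ and the cyclotomic variable.

\begin{lemma}\label{nonzero}
The series $\delta(g)$ does not vanish at $W=1$, $t=\tau$.
\end{lemma}

\paragraph{Proof} Let $C'$ be the limit complex for $\Sigma\cup\{\fl_1,\dots,\fl_r\}$ and the character $\xi_0\prod_j(1+y)^{x_{\fl_j}}$, over $\ri[1/p][[y]]$. We must show that its determinant has order exactly $r$ in $y$. At $y=0$, the exact triangle and (\ref{eval}) give
\[
H^1(C')=\bigoplus_j(V\otimes\ri)^{\sigma_j=1},\qquad H^2(C')=H^2(C_\Sigma(\xi_0))[1/p].
\]
Both have dimension $r$, so it suffices to show that the Bockstein map between them is bijective. It sends a vector $v$ in the $j$-th summand to the image of the local class $\pm x_{\fl_j}\cup v$. By local duality this pairs with a class $s$ in the dual of $H^2$ to $\langle v,s(\sigma_j)\rangle$, times a unit depending only on $j$. By (\ref{eval}) this pairing is perfect. \qed

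\subsection{Comparison of leading terms}

\begin{proposition}\label{lead}
We have $\Xi:=[g]_0[g]_1\big([\cL]_1[g]_0-[\cL]_0[g]_1\big)=0$.
\end{proposition}

\paragraph{Proof} Fix $b$. Specialize $W$ to a root of unity of order $p^e$, with $1\le e\le b$, and $t$ to a character $\zeta$ of order at most $p^e$. As $e$ varies these points are Zariski dense. So it suffices to prove that $\Xi$ vanishes at them after the first limit.

Write $\eta=W^{x_\fw}=\eta^+\eta^-$ with $(\eta^\pm)^c=(\eta^\pm)^{\pm1}$. The character $\psi=\eta^+\zeta$ has order $p^e$ and cuts out $K'=KF'$, for a cyclic extension $F'/F$ unramified at $N$. For every $a$ modulo $p^e$ the series
\[
\cL_{\Sigma\cup\fw\cup\fw^c}(\chi_n\eta^-\psi^az)
\]
is congruent, modulo the maximal ideal of the coefficient ring, to a unit times $\cL_n(z)$. By (\ref{modp}) and the first hypothesis of Theorem \ref{div} it is non-zero. So it is enough to treat the finite order specializations $\kappa$ of $z$ at which none of these series vanishes. We may assume that $[g]_0[g]_1\ne0$ there.

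Put $\chi=\chi_n\eta^-\kappa$, a ring class character. The case $a=0$ shows that $L(E/K,\chi,s)$ has root number $+1$. As $F'/F$ is Galois of odd degree, the algebra $B$ of \S6.1 exists.

Impose $(1+y_j)(1+y'_j)=1$. Then $\xi=\chi\psi x$, where $x$ is a ring class character depending on $X$ and $y$. Let $\cL^{(a)}(X,y)$ be the limit of $\cL_Q(\chi\psi^ax)$, so that $\cL=\cL^{(1)}$. We work in the local ring of the origin $X=1$, $y=0$, in characteristic zero. We have
\[
\chi\psi^a(\fl_j)=W^{[k:\Q](a-1)/2},\qquad\chi\psi^a(\fl_j^c)=W^{[k:\Q](a+1)/2}.
\]
So for $a\ne\pm1$ no Euler factor vanishes at the origin, and $\cL^{(a)}$ is a unit there.

The initial form of $g|_{X=1}$ is a non-zero multiple of $y_1\cdots y_r$, and $g|_{y=0}\ne0$. Hence $g$ is square-free at the origin and prime to $(X-1)y_1\cdots y_r$. Take a $\overline\Q_p$-point near the origin at which $g=0$ and $(X-1)y_1\cdots y_r\neq0$. It defines characters $x_i$, modulo powers of $p$ tending to infinity, which satisfy (1) and (2). Since $g_Q(\chi\psi x_i)\to0$ and the matrices have bounded size, the exponent of $H^2$ tends to infinity. Duality gives Selmer classes over $K$ of order tending to infinity, and they restrict injectively to $K'$. By Proposition \ref{BDprop},
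\[
\Theta(\chi x_i)\,\Theta(\chi^{-1}x_i^{-1})\longrightarrow0 .
\]

For complex characters $x$ we have $L(E/K',\chi x,1)=\prod_aL(E/K,\chi\psi^ax,1)$. By (\ref{interp}) and (\ref{wald}), a fixed non-zero multiple of $\prod_a\cL_Q(\chi\psi^ax)$ equals $\Theta(\chi x)\Theta(\chi^{-1}x^{-1})$ times the value at $x$ of an integral element of the group ring. This holds for all $x$ ramified at $\fr$ and at every $\fl_j$. So it becomes an identity in the group ring after multiplication by $(X-1)y_1\cdots y_r$, and we can evaluate it at $x_i$. We conclude that $\cL^{(1)}\cL^{(-1)}$ vanishes at our point.

The character $\chi\psi^{-1}x$ is the inverse of $(\chi\psi x)^c$. The functional equation therefore relates $\cL_Q(\chi\psi^{-1}x)$ to $\cL_Q(\chi\psi x)$, for the same characters $x$. The factors involved are constants, group elements, Gauss sums at the auxiliary primes, and Euler factors at $m$ and $\fw\fw^c$. The Gauss sums are units of the group ring, and the Euler factors do not vanish near the origin. So $\cL^{(1)}$ vanishes at our point in any case.

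Such points are dense in every branch of $g=0$ through the origin, and $g$ is square-free. Hence $\cL=vg$ with $v$ regular at the origin. Comparing initial terms gives $[\cL]_0=v(0)[g]_0$ and $[\cL]_1=v(0)[g]_1$. \qed

\paragraph{Proof of Theorem \ref{div}} Put $z=1$. If $k=\Q$, then $\Psi=\Psi^0$ for $\Psi=\cL,g$. If $k\ne\Q$, then (\ref{interp}) and Shapiro's lemma give $\Psi\doteq C\,\Psi^0\Psi^D$, where $C$ is a non-zero constant and $\Psi^D$ belongs to the twist by $\epsilon_D$. The $\fl_j$ are inert in $K/K^0$, so all the auxiliary Euler factors of this twist are units. By hypothesis, then, $\Psi^D$ is non-zero at $X=1$, $y=y'=0$. Up to units, its value there is a common factor of $[\Psi]_0$ and $[\Psi]_1$.

By (\ref{shape}) and Lemma \ref{nonzero}, $[g]_0[g]_1\ne0$. We work in a domain, so we can cancel these factors and the powers of $W-1$ in Proposition \ref{lead}. Putting $W=1$ afterwards gives
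\[
\delta(\cL)\,g_\Sigma(\chi_nt)\doteq\delta(g)\,\cL_\Sigma(\chi_nt).
\]
By Lemma \ref{nonzero}, the order of $g_\Sigma(\chi_nt)$ at $\tau$ is at most that of $\cL_\Sigma(\chi_nt)$. As $\tau$ was an arbitrary zero, the theorem follows. \qed

\section{The main conjecture}

We now prove Theorem \ref{main}. In case (II), Kato's divisibility \cite[Theorem 17.4]{Kato2} and Lemma \ref{image} give the cyclotomic main conjecture with $\mu=0$. So we have it in both cases. Let $a_0\in\Lambda_0$ be the measure with $a_0(\psi)=R(\psi)$. It is the $p$-adic $L$-function of $E$ without its Euler factors at $m$.

\paragraph{The algebraic side:} Form the Selmer complex of Section 2 over $\Q$, with coefficients in $\Lambda(G)$ and with $Q$ the set of primes dividing $m$. It is a map between two projective modules. They have equal ranks at each character of $(\Z/p)^\times$, so we may represent it by a square matrix $M$. Since $\mu=0$, Nakayama's lemma shows that the cokernel $H^2$ is $S$-torsion. So $M$ defines $\xi\in K_1(\Lambda(G)_S)$ with $\partial\xi=[H^2]$.

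We compare $H^2$ with $\cX$. Over $\Q_{FT}$ the local $H^1$ of $E[p^\infty]$ vanishes at $m$, and its unramified part vanishes at $N$. At $p$ the Kummer condition is the one given by $T^+$, by \cite{CG}. There are finitely many primes above $p$, and their residue fields are finite. So $H^2$ and $\cX$ differ by a finite module. A finite module has class zero, since each simple one is the cokernel of $p$ on a twist of $\Z_p$. Hence $\cX$ is $S$-torsion and $\partial\xi=[\cX]$.

Put $g_n=\theta_n(\xi)\in\Lambda_n$, so that $g_n\doteq g_\Sigma(\chi_nt)$ for $n\ge1$. The cyclotomic main conjecture and (\ref{eulerg}) give $g_0\doteq a_0$. Since $\chi_n\equiv1$ we have $g_n\equiv N_{0,n}(g_0)\pmod p$. By Lemmas \ref{wall} and \ref{log}, the sequence $(g_n)$ satisfies (\ref{kato}).

\paragraph{The analytic side:} Fix $n$ and apply Theorem \ref{cong} with $k=\Q$. By Proposition \ref{first}(i) and (\ref{modp}), $\cL_j(t)\not\equiv0\pmod p$ for $j\le n$. By (\ref{interp}) it is the product of $N_{0,j}(a_0)$, a group element and a constant. So this constant is a unit. Define
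\[
a_j=N_{0,j}(a_0)\,\cL_j(\chi_jt)/\cL_j(t)\ \doteq\ \cL_j(\chi_jt).
\]
As $\chi_j$ is trivial on $\A_{F_j}^\times$, formula (\ref{interp}) gives $a_j(\psi)=R(\rho_j\otimes\psi)$ for all $\psi$ of finite order. In particular $a_j$ does not depend on $n$. It is unchanged when $\chi_j$ is replaced by a Galois conjugate, so $a_j\in\Lambda_j$, and $a_j\equiv N_{0,j}(a_0)\pmod p$. The norm relations required in Lemma \ref{log} follow from the Artin formalism for $R$. Thus $(a_n)$ satisfies (\ref{kato}).

\paragraph{Conclusion:} The hypotheses of Theorem \ref{div} hold. The first is Proposition \ref{first}(ii), and $g_n\ne0$ was seen above. In case (I) both elements attached to $\chi_n\epsilon_Dt$ have non-zero reduction, because $\mu=0$ for $E^D$. For the analytic one we use Proposition \ref{first}(i) and (\ref{modp}). So $g_n$ divides $a_n$ up to a power of $p$.

Modulo $p$, both $g_n$ and $a_n$ are unit multiples of $N_{0,n}(a_0)\not\equiv0$. They therefore have vanishing $\mu$-invariant and equal Weierstrass degree. Hence $a_n/g_n\in\Lambda_n^\times$, which is the cyclotomic main conjecture for $E\otimes\rho_n$.

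We finish as in the strategy of Burns and Kato (see \cite{Kakde}). The units $a_n/g_n$ satisfy (\ref{kato}). By Kato's theorem they equal $\theta_n(v)$ for some $v\in K_1(\Lambda(G))$. Put $\cL_E=v\xi$. Then $\partial\cL_E=[\cX]$ and $\theta_n(\cL_E)=a_n$ for all $n\geq0$. Every irreducible Artin representation of $G$ has the form $\rho_n\otimes\psi$ with $n\ge0$. So $\cL_E(\rho)=R(\rho)$ for all $\rho$. \qed

\section{Remarks on the case $p>3$}

We used $p=3$ only in Section 5 and in the choice of $D$. For $k=\Q$ the other sections prove the following.

\begin{theorem}
Let $p$ be any odd prime and assume (a), (b), (c). Assume the cyclotomic main conjecture for $E$ over $\Q(\mu_{p^\infty})$, with $\mu=0$. If the measure $\cL_1$ of Theorem \ref{cong} over $\Q(\mu_p)$ satisfies $\cL_1(t)\not\equiv0$ and $\cL_1(z)\not\equiv0\pmod p$, then the Conjecture holds.
\end{theorem}

We have not verified the last two conditions for $p>3$. Given $\mu=0$, the first says that the period of $\cL_1$ agrees with $(\Omega_+(E)\Omega_-(E))^{(p-1)/2}$ up to a unit. That period is a Petersson norm over $\Q(\mu_p)^+$ divided by the order of an adjoint Selmer group. So this is the question on the Tamagawa number conjecture for the adjoint of $E$ that is raised at the end of \cite{Boug}. The second condition is an analogue of Vatsal's theorem. For $k=\Q$ it can hold only if $E$ has root number $+1$ over $\Q(\mu_p)$, and otherwise one would have to pass to an auxiliary field as in case (I). Both conditions concern only the first layer of the tower.

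\end{document}
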